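\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Stable minimal hypersurfaces of $\R^7$ complete away from a small set]{Stable minimal hypersurfaces of $\R^7$ that are complete away from a small set}
\author{Claude}
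\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a two-sided stable minimal hypersurface of $\R^7$ is flat if it is complete away from a point, or more generally away from a closed set of zero $\frac54$-dimensional Hausdorff measure. No area bound, properness or embeddedness is assumed. This settles the last open dimension of the singular stable Bernstein problem.
\end{abstract}

\maketitle

\section{Introduction}

By the work of do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov \cite{dCP,FS,Pog}, a complete two-sided stable minimal surface of $\R^3$ is a plane. Gulliver and Lawson \cite{GL} showed that such a surface is still flat if completeness fails at one point of $\R^3$. This is the statement that one needs in order to blow up an isolated singularity. The \emph{singular stable Bernstein problem}, raised in \cite[Section 13]{Cho}, asks whether it remains true for hypersurfaces of $\R^{n+1}$. The Simons cone \cite{Sim} shows that it is false for $n\ge7$, and Hong and Wang \cite{HW} have recently proved it for $3\le n\le5$. Here we treat the remaining case $n=6$.

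Let us fix the terminology. We write $\Delta=\Div\nabla$, and integrals are taken with respect to the induced Riemannian measure. Let $E\subset\R^{n+1}$ be a closed set, and let $F\colon M^n\to\R^{n+1}\setminus E$ be a two-sided minimal immersion of a connected manifold without boundary, with induced metric $g$ and second fundamental form $A$. We say that $F$ is
\begin{itemize}
\item \emph{stable} if
\begin{equation}\label{stab}\tag{Stab}
\forall\varphi\in C_c^\infty(M)\colon\quad\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2,
\end{equation}
\item \emph{complete away from $E$} if $F$ converges to a point of $E$ along every curve of finite length that leaves all compact subsets of $M$.
\end{itemize}
Our main result allows singular sets much larger than a point, for instance any closed set of Hausdorff dimension one.

\begin{thm}\label{main}
Let $E\subset\R^7$ be a closed set with $\cH^{5/4}(E)=0$. If $F\colon M^6\to\R^7\setminus E$ is a two-sided stable minimal immersion that is complete away from $E$, then $F$ is an isometry onto $\Pi\setminus E$ for some affine hyperplane $\Pi$.
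\end{thm}

The exponent $5/4$ comes from the method, and we do not claim that it is optimal. Together with \cite{GL,HW,Sim}, the case $E=\{0\}$ gives the full answer to the problem.

\begin{crl}\label{alldim}
Let $n\ge2$. All the two-sided stable minimal immersions $M^n\to\R^{n+1}\setminus\{0\}$ that are complete away from the origin are flat if and only if $n\le6$.
\end{crl}

Theorem~\ref{main} also has a local version. Let $\bB$ be the open unit ball of $\R^7$.

\begin{thm}\label{local}
Let $F\colon M^6\to\bB\setminus\{0\}$ be a two-sided stable minimal immersion that is complete away from $\{0\}\cup\partial\bB$. After adding a discrete set of points to $M$, the map $F$ extends to a smooth stable minimal immersion that is complete away from $\partial\bB$. Moreover $|A|\le C/(1-|F|)$ for a universal constant $C$.
\end{thm}

Two groups of earlier results are close to ours.
\begin{itemize}
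\item When the immersion is proper and has locally bounded area, singular sets of zero $\cH^{n-2}$-measure are removable for $n\le6$. See Schoen--Simon \cite{SS} for embeddings, and Bellettini \cite{Bel} and Minter--Xiao \cite{MX} for immersions. In our setting infinitely many sheets may accumulate near $E$, so these theorems do not apply.
\item When $E$ is empty, no area bound is needed. This is due to Chodosh--Li for $n=3$ (\cite{CL}, see also \cite{CMR,CCMMR}), to Chodosh--Li--Minter--Stryker for $n=4$ \cite{CLMS}, to Mazet for $n=5$ \cite{Maz} and to Hong--Li--Wang for $n=6$ \cite{HLW}.
\end{itemize}
The proof in \cite{HW} rests on $\mu$-bubble estimates such as those of \cite{CLMS,Maz}, which are available only for $n\le5$. The proof in \cite{HLW} uses the Green function of the Laplacian. It starts from a reduction to bounded curvature and from the compactness of the level sets, and neither is at our disposal when $E\neq\emptyset$. Our proof of Theorem~\ref{main} does not rely on the theorem of \cite{HLW}. For $E=\emptyset$ it gives a new proof of that theorem, in which the computer-verified inequalities are replaced by a table of six lines that can be checked by hand.

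The main new point is to work with the Green function $G$ of the Schr\"odinger operator
$$-\Delta-\tfrac12|A|^2 .$$
We study the integrals of $|\nabla\log G|^4G^s$ away from the pole. On a hyperplane they converge exactly when $s>1/2$. The potential slows down the decay of $G$ where there is curvature, so that a curved scale-invariant geometry would have a critical exponent strictly larger than $1/2$. For such exponents the Bochner formula has a positive term to spare, and stability converts it into a control of $|A|$.

The proof has three stages.
\begin{enumerate}[i)]
\item Stability alone gives weighted bounds on $G^{6/5}$. With a conformal change in the manner of \cite{GL}, they produce cut-off functions that remove both $E$ and infinity.
\item For each $s\in(1/2,6/5]$ we find a vector field whose divergence with respect to the weight $G^s$ is positive. This allows us to lower the exponent from $6/5$ towards $1/2$.
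\item At $s=1/2$ we compare the flux at the pole with the flux at infinity, using a sharp Hardy inequality.
\end{enumerate}
Several ideas are borrowed. The continuation in the exponent, the comparison of fluxes at the critical exponent, the use of the divergence of $A^2$, and the idea of applying stability to $|A|$ and $|\nabla G|$ simultaneously all come from \cite{HLW}. The Bochner identity that we use goes back to Colding's monotonicity formulas \cite{Col}, and the combination of Simons' identity with stability is due to Schoen--Simon--Yau \cite{SSY}.

Section~\ref{sec:green} contains the construction of $G$ and of the cut-off functions. Section~\ref{sec:div} is devoted to the pointwise inequalities, and Section~\ref{sec:mom} to their integral consequences. The theorems are proved in Section~\ref{sec:proof}. An appendix records two algebraic facts about $A$.

\section{The Green function of a Schr\"odinger operator}\label{sec:green}

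Until the end of the proof of Theorem~\ref{main}, $F$ and $E$ satisfy its hypotheses. We fix $o\in M$ and translate so that $F(o)=0$; in particular $0\notin E$. We set
$$S=|A|^2,\qquad r=|F|,\qquad d=\dist_g(o,\cdot).$$
Let $B$ be a small closed geodesic ball centered at $o$. Let $\eta\colon M\to[0,1]$ be a smooth function that vanishes near $o$ and equals $1$ outside $B$.

For $y\in\R^7$ and $\delta\ge0$, the function $\rho=(|F-y|^2+\delta^2)^{1/2}$ satisfies $|\nabla\rho|\le1$, and $\Delta\rho^2=12$ by minimality. Hence, where $\rho>0$,
\begin{equation}\label{radial}
-\Delta\rho^{-k}=k\rho^{-k-2}\left(6-(k+2)|\nabla\rho|^2\right).
\end{equation}

\subsection{Two positive solutions}
The manifold $M$ is not compact, so \eqref{stab} provides a smooth function $v>0$ with
$$\Delta v+Sv=0.$$
This is \cite[Theorem 1]{FS}, whose proof by exhaustion does not use completeness.

Let $B\subset\Omega_1\Subset\Omega_2\Subset\cdots$ be an exhaustion of $M$ by smooth connected relatively compact domains. By \eqref{stab}, we have $-\Delta-\frac12S\ge-\frac12\Delta$ as quadratic forms. So there is a positive Dirichlet Green function $G_j$ on $\Omega_j$ with
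$$-\Delta G_j-\tfrac12SG_j=4\pi^3\delta_o,$$
and $G_j$ increases with $j$. The function $\varphi_j=G_j-(1-\eta)G_1$ lies in $H^1_0(\Omega_j)$ and solves $(-\Delta-\frac12S)\varphi_j=f_0$ for a fixed $f_0\in C_c^\infty(M)$. Therefore $\frac12\int|\nabla\varphi_j|^2\le\int f_0\varphi_j$, and the Michael--Simon inequality \cite{MS} bounds $\varphi_j$ in $L^3$. It follows that $G_j$ converges to a positive solution $G$ of the same equation on $M$.

The unit $5$-sphere has area $\pi^3$, so the usual expansion at the pole reads
\begin{equation}\label{pole}
\nabla^i\left(G-d^{-4}\right)=o\left(d^{-4-i}\right),\qquad i=0,1,2 .
\end{equation}
The same expansion holds with $r^{-4}$ in place of $G$. Shrinking $B$, we assume that $G>1$ on $B$.

\subsection{Weighted bounds}
\begin{lemm}\label{apriori}
We have
$$\int_{M\setminus B}\frac{G^{6/5}}{(1+r^2)^2}<\infty,$$
and there is a constant $C$ such that
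$$\forall y\in E,\ \forall\delta>0\colon\quad\int_{\{|F-y|\le2\delta\}\setminus B}G^{6/5}\le C\delta^{21/4}.$$
\end{lemm}

\begin{proof}
Let $f=G_j^{3/5}$. On $\Omega_j\setminus\{o\}$,
$$\Delta f^2=\tfrac23|\nabla f|^2-\tfrac35Sf^2\ge\tfrac35\left(|\nabla f|^2-Sf^2\right).$$
Both $f^2$ and $\nabla f^2$ vanish on $\partial\Omega_j$. By the Hopf lemma, $|\nabla f|^2$ is integrable near $\partial\Omega_j$. Let $h$ be a smooth function on $M$ that vanishes near $o$. Then $fh\in H^1_0(\Omega_j)$, and stability gives
\begin{align*}
0&\le\int_{\Omega_j}h^2\left(|\nabla f|^2-Sf^2\right)+\int_{\Omega_j}f^2\left(|\nabla h|^2-\tfrac12\Delta h^2\right)\\
&\le\tfrac53\int_{\Omega_j}f^2\Delta h^2+\int_{\Omega_j}f^2\left(|\nabla h|^2-\tfrac12\Delta h^2\right).
\end{align*}
In other words $\int_{\Omega_j}f^2\left(-7\Delta h^2-6|\nabla h|^2\right)\le0$.

We choose $h=\eta\rho^{-k/2}$ with $0<k<56/17$. By \eqref{radial}, outside $B$ we have
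$$-7\Delta h^2-6|\nabla h|^2\ge\tfrac k2(56-17k)\rho^{-k-2}.$$
Since $G_j\le G$, the integral over $B$ is bounded in terms of $k$ and of a positive lower bound for $\rho$ on $B$. Letting $j\to\infty$, we obtain
$$\int_{M\setminus B}G^{6/5}\rho^{-k-2}\le C .$$
The first assertion is the case $k=2$, $y=0$, $\delta=1$. For the second one we take $k=13/4<56/17$ and $y\in E$. Then $\rho\ge\dist(F(B),E)>0$ on $B$, while $\rho\le\sqrt5\,\delta$ on $\{|F-y|\le2\delta\}$.
\end{proof}

\subsection{Cut-off functions}
\begin{defi}
A \emph{cut-off sequence for the exponent $s$} is a sequence of compactly supported Lipschitz functions $\chi_i\colon M\to[0,1]$ such that every compact set lies in $\{\chi_i=1\}$ for $i$ large, and
$$\lim_{i\to\infty}\int_M|\nabla\chi_i|^4G^s=0.$$
\end{defi}

The next proposition is the only step in the proof of flatness where the size of $E$ and the completeness hypothesis are used.

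\begin{prop}\label{cutoff}
There is a cut-off sequence for the exponent $6/5$.
\end{prop}

\begin{proof}
Let $\phi(t)=\min\{1,(2-t)_+\}$. We define $\chi_i$ as a product of three functions. The first one is $\chi_i'=\phi(r/i)$. By Lemma~\ref{apriori}, $\int|\nabla\chi'_i|^4G^{6/5}\to0$.

Next we cover the compact set $E\cap\{|y|\le2i\}$ by finitely many open balls, with centers $y_l\in E$ and radii $\delta_l$ such that $\sum_l\delta_l^{5/4}\le1/i$. We set
$$\chi_i''=\min_l\big(1-\phi(|F-y_l|/\delta_l)\big),$$
and $\chi''_i=1$ if there is nothing to cover. The image of a compact subset of $M$ is at positive distance from $E$, so $\chi_i''=1$ on this subset for $i$ large. By Lemma~\ref{apriori}, for $i$ large,
$$\int_M|\nabla\chi_i''|^4G^{6/5}\le C\sum_l\delta_l^{-4}\delta_l^{21/4}\le C/i .$$

The product $\chi_i'\chi_i''$ vanishes outside $F^{-1}(K_i)$, for a compact set $K_i\subset\R^7\setminus E$. As $F$ need not be proper, a third factor is required. Choose a smooth function $\varpi$ on $\R^7\setminus E$ with $\varpi\ge\max\{1,1/\dist(\cdot,E)\}$, and let $\tilde g=(\varpi\circ F)^2g$. A curve of finite $\tilde g$-length has finite $g$-length, and $\log\dist(F,E)$ is bounded below along it. So it cannot leave all compact sets, and $\tilde g$ is complete.

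The function $\chi_i'''=\phi(\dist_{\tilde g}(o,\cdot)/L_i)$ thus has compact support. On $F^{-1}(K_i)$ its gradient is at most $\max_{K_i}\varpi/L_i$, and $G^{6/5}$ is integrable on $F^{-1}(K_i)\setminus B$ by Lemma~\ref{apriori}. If $L_i\ge i$ is large enough, $\chi_i=\chi_i'\chi_i''\chi_i'''$ has the required properties.
\end{proof}

\section{A positivity result for weighted divergences}\label{sec:div}

The computations of this section are pointwise on $M\setminus\{o\}$. We fix $s\in[1/2,6/5]$ and put
$$w=\nabla\log G,\qquad N=|w|^2,\qquad U=\nabla^2\log G,\qquad z=\nabla\log v .$$
The equations for $G$ and $v$ become
$$\tr U=-N-\tfrac12S,\qquad\Div z=-|z|^2-S .$$
We denote by $T^\circ$ the trace-free part of a symmetric $2$-tensor $T$, and we let $Z=(U-\frac12w\otimes w)^\circ$. This tensor vanishes on a hyperplane, and
\begin{equation}\label{UZ}
U=Z+\tfrac12w\otimes w-\left(\tfrac14N+\tfrac1{12}S\right)g .
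\end{equation}
The weighted divergence of a vector field $V$ is
$$\Div_sV=G^{-s}\Div(G^sV)=\Div V+s\la V,w\ra .$$

\subsection{Five vector fields}
Let
$$\theta=\tfrac s2+\tfrac16,\qquad\zeta=z-\theta w,\qquad\xi=\la w,\zeta\ra .$$
Then $\Div_sw=-(1-s)N-\frac12S$ and $\Div_s\zeta=-J$, where
$$J=|\zeta|^2+\tfrac13\xi-\theta(1-\theta)N+\left(1-\tfrac\theta2\right)S .$$
We consider
\begin{gather*}
V_1=Uw+\tfrac12\big((1-s)N+S\big)w,\qquad V_2=2A^2w-Sw,\qquad V_3=-N\zeta,\\
V_4=\tfrac12\nabla S-\tfrac{1+s}2Sw,\qquad V_5=-S\zeta .
\end{gather*}

\begin{lemm}\label{five}
The weighted divergences of these fields are
\begin{align*}
\Div_sV_1&=|Z|^2-|Aw|^2+\tfrac12\left(s-\tfrac12\right)\left(\tfrac32-s\right)N^2+\tfrac{3s-2}4NS-\tfrac5{24}S^2,\\
\Div_sV_2&=2\la Z,A^2\ra+(1+2s)|Aw|^2-\left(s-\tfrac12\right)NS+\tfrac13S^2,\\
\Div_sV_3&=-2Z(w,\zeta)-\tfrac12N\xi+\tfrac16S\xi+NJ,\\
\Div_sV_4&=|\nabla A|^2-\tfrac12\la\nabla S,w\ra+\tfrac{1-s^2}2NS-\tfrac{3-s}4S^2,\\
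\Div_sV_5&=-\la\nabla S,\zeta\ra+SJ .
\end{align*}
\end{lemm}

\begin{proof}
Let $D=N+\frac12S$, so that $V_1=Uw+Dw-\frac{1+s}2Nw$. The Ricci tensor of $M$ is $-A^2$, hence $\Div U=-\nabla D-A^2w$. Since $\nabla N=2Uw$, we get
\begin{align*}
\Div_s(Uw+Dw)&=|U|^2-D^2-|Aw|^2+sU(w,w)+sDN,\\
\Div_s(Nw)&=2U(w,w)-DN+sN^2 .
\end{align*}
The first formula follows, because
$$|U|^2-U(w,w)=|Z|^2+\tfrac16\left(D+\tfrac12N\right)^2-\tfrac14N^2.$$
By the Codazzi equation the tensor $2A^2-Sg$ is divergence free. Therefore
$$\Div_sV_2=\la2A^2-Sg,\,U+s\,w\otimes w\ra,$$
and \eqref{UZ} gives the second formula. The third one follows from $\Div_sV_3=-2U(w,\zeta)+NJ$ and \eqref{UZ}. The fourth one follows from Simons' identity $\frac12\Delta S=|\nabla A|^2-S^2$ \cite{Sim}, and the last one is the product rule.
\end{proof}

\subsection{Choice of the coefficients}
We split $[1/2,6/5]$ into the three intervals $[0.5,0.57]$, $[0.57,0.65]$ and $[0.65,1.2]$. On each of them we set
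$$V=V_1+cV_2+\lambda V_3+mV_4+\mu V_5,$$
where $c,m,\mu$ are the constants given in Table~\ref{table}, and $\lambda$ is the affine function of $s$ whose values at the two endpoints are given there. At a common endpoint either choice may be used. We also let
$$Y=\left(cA^2-\tfrac\lambda2(w\otimes\zeta+\zeta\otimes w)\right)^\circ .$$

\begin{table}[ht]
\centering
$\begin{array}{ccc|cc|ccc|ccc}
c&m&\mu&s&\lambda&\alpha&\beta&\gamma&P\ge&Q\ge&R\ge\\ \hline
1&3&3&0.5&0&0.625&-0.75&0.9&0&0.020&0.091\\
&&&0.57&0.1&0.765&-0.65&0.9&0.0070&-0.047&0.090\\ \hline
0.7&1.8&1.8&0.57&0.1&0.273&-0.38&0.54&0.0070&-0.033&0.063\\
&&&0.65&0.22&0.385&-0.296&0.54&0.0068&-0.034&0.063\\ \hline
0.5&0.6&0.73&0.65&0.22&0.075&-0.0725&0.07665&0.0068&0.019&0.023\\
&&&1.2&0.5&0.625&0.0675&0.07665&0.0096&0.045&0.005
\end{array}$
\medskip
\caption{The coefficients, and the quantities defined in \eqref{abc} and \eqref{PQR}. The last three columns are lower bounds. All other entries are exact.}\label{table}
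\end{table}

\begin{prop}\label{positive}
There is a universal constant $c_0>0$ such that, for every $s\in[1/2,6/5]$,
$$\Div_sV\ge|Z+Y|^2+c_0\left(\left(s-\tfrac12\right)N^2+NS+S^2\right).$$
\end{prop}

\begin{proof}
We add the identities of Lemma~\ref{five}. The terms that contain $Z$ add up to $|Z+Y|^2-|Y|^2$, and Lemma~\ref{eigen} gives
$$|Y|^2\le\tfrac8{15}c^2S^2-2c\lambda\left(\la Aw,A\zeta\ra-\tfrac16S\xi\right)+\lambda^2\left(\tfrac12N|\zeta|^2+\tfrac13\xi^2\right).$$
Put $X=\frac m2w+\mu\zeta$. By Lemma~\ref{kato}, the terms that contain $\nabla A$ add up to
$$m|\nabla A|^2-\la\nabla S,X\ra\ge-\tfrac1{3m}S|X|^2-\tfrac1{2m}|AX|^2 .$$
After these two substitutions, the coefficient of $S|\zeta|^2$ is $\mu-\frac{\mu^2}{3m}\ge0$, and that of $N|\zeta|^2$ is $\lambda-\frac12\lambda^2\ge0$. We may therefore use $S|\zeta|^2\ge\frac65|A\zeta|^2$ (Lemma~\ref{eigen}) and $N|\zeta|^2\ge\xi^2$. The terms that contain $\xi$ then add up to
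$$\lambda\left(1-\tfrac56\lambda\right)\xi^2-\tfrac\lambda6\big(N+(2c-1)S\big)\xi\ \ge\ -e\,\big(N+(2c-1)S\big)^2,\qquad e=\frac\lambda{144-120\lambda}.$$
Collecting what remains, we obtain
\begin{equation}\label{collected}
\Div_sV\ge|Z+Y|^2+\Big[\alpha|Aw|^2+2\beta\la Aw,A\zeta\ra+\gamma|A\zeta|^2\Big]+\Big[PN^2+QNS+RS^2\Big],
\end{equation}
where
\begin{equation}\label{abc}
\alpha=c(1+2s)-1-\frac m8,\qquad\beta=c\lambda-\frac\mu4,\qquad\gamma=\frac{6\mu}5-\frac{9\mu^2}{10m},
\end{equation}
and
\begin{equation}\label{PQR}
\begin{aligned}
P&=\tfrac12\left(s-\tfrac12\right)\left(\tfrac32-s\right)-\lambda\theta(1-\theta)-e,\\
Q&=\tfrac{3s-2}4-c\left(s-\tfrac12\right)+\lambda\left(1-\tfrac\theta2\right)+m\left(\tfrac5{12}-\tfrac{s^2}2\right)-\mu\theta(1-\theta)-2(2c-1)e,\\
R&=-\tfrac5{24}+\tfrac c3-\tfrac8{15}c^2-\tfrac{3-s}4m+\mu\left(1-\tfrac\theta2\right)-(2c-1)^2e .
\end{aligned}
\end{equation}

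We now reduce to the endpoints. On each interval $\alpha,\beta,\gamma$ are affine in $s$. In every line of the table we have $\alpha,\gamma>0$ and $\alpha\gamma\ge\beta^2$. Hence the first bracket in \eqref{collected} is non-negative for all $s$.

The functions $P,Q,R$ are concave on each interval. Indeed $e$ is convex in $s$ and $2c-1\ge0$. Once the terms in $e$ are removed, the second derivatives of $P,Q,R$ are respectively
$$-1+\tfrac\lambda2+\lambda'\left(s-\tfrac23\right),\qquad\tfrac12(\mu-2m-\lambda'),\qquad0 .$$
They are non-positive, because $\lambda\le\frac12$, $\mu<2m$, $\lambda'>0$, and $\lambda'=\frac{28}{55}$ when $s\ge\frac23$.

In every line of the table except the first, we have $P,R>0$ and either $Q>0$ or $Q^2<4PR$. As $N,S\ge0$, the second bracket in \eqref{collected} is then at least a positive multiple of $N^2+NS+S^2$. In the first line $P=0$ and $Q,R>0$. So there is $c_0>0$ such that
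$$\forall N,S\ge0\colon\quad PN^2+QNS+RS^2\ge c_0\left(\left(s-\tfrac12\right)N^2+NS+S^2\right)$$
at both ends of each interval. The left side is concave in $s$ and the right side is affine, so the inequality holds for all $s$.
\end{proof}

\subsection{Coercive fields}
In order to absorb cut-off errors, we also need to control $\nabla A$ and $z$. Let
$$\cD=|Z|^2+|\nabla A|^2+S\left(N+S+|z|^2\right),\qquad\cE=\cD+N\left(N+|z|^2\right).$$

\begin{coro}\label{coercive}\leavevmode
\begin{enumerate}[i)]
\item For every $s_0\in(1/2,6/5]$ there is a constant $C$ such that, for each $s\in[s_0,6/5]$, some smooth vector field $W$ on $M\setminus\{o\}$ satisfies
$$\cE\le C\Div_sW\qquad\text{and}\qquad|W|\le C\cE^{3/4}.$$
\item There are a constant $C$ and a smooth vector field $W$ on $M\setminus\{o\}$ such that
$$\cD\le C\Div_{1/2}W\qquad\text{and}\qquad\left|W-\tfrac12Nw\right|\le C(N+S)^{1/2}\cD^{1/2}.$$
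\end{enumerate}
\end{coro}

\begin{proof}
By Lemma~\ref{kato}, $|\la\nabla S,\zeta\ra|\le\frac{\sqrt3}2(|\nabla A|^2+S|\zeta|^2)$. Thus Lemma~\ref{five} and Young's inequality give
\begin{align*}
\Div_s(V_4+V_5)&\ge\tfrac1{10}\left(|\nabla A|^2+S|\zeta|^2\right)-CS(N+S),\\
\Div_s(2V_1+V_3)&\ge\tfrac1{10}\left(|Z|^2+N|\zeta|^2\right)-C(N+S)^2,
\end{align*}
with $C$ universal. Note also that $|z|^2\le2|\zeta|^2+2N$.

For i) we take $W=V+\tau(2V_1+V_3+V_4+V_5)$, with $\tau>0$ small depending on $s_0$. For ii) we take $s=1/2$ and $W=V+\tau(V_4+V_5)$ with $\tau>0$ small. In the second case $\lambda=0$ and $c=1$, so that $|Z|^2\le2|Z+Y|^2+2S^2$. In both cases the lower bound on the divergence follows from Proposition~\ref{positive}.

Finally, \eqref{UZ} gives $V_1=Zw+(\frac34-\frac s2)Nw+\frac5{12}Sw$. Hence
$$\left|V_1-\left(\tfrac34-\tfrac s2\right)Nw\right|+|V_2|+|V_4|+|V_5|\le C(N+S)^{1/2}\cD^{1/2},\qquad|Nw|+|V_3|\le C\cE^{3/4}.$$
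Since $(N+S)^2\le2\cE$, the bounds on $W$ follow.
\end{proof}

\section{Moments of the Green function}\label{sec:mom}

\subsection{Above the Euclidean exponent}
\begin{prop}\label{moments}
For every $s\in(1/2,6/5]$ we have $\int_{M\setminus B}\cE\,G^s<\infty$, and there is a cut-off sequence for the exponent $s$.
\end{prop}

\begin{proof}
Fix $s_0\in(1/2,6/5]$, let $s\in[s_0,6/5]$, and let $W$ be given by Corollary~\ref{coercive}~i). If $\varphi\ge0$ is Lipschitz with compact support in $M\setminus\{o\}$, then
$$\int_M\varphi^4G^s\Div_sW=-4\int_M\varphi^3G^s\la W,\nabla\varphi\ra .$$
By H\"older's inequality, there is a constant $C_0$ depending only on $s_0$ such that
\begin{equation}\label{cacc}
\int_M\cE\,G^s\varphi^4\le C_0\int_MG^s|\nabla\varphi|^4 .
\end{equation}
Choose $a_0>0$ with $27C_0(a_0/4)^4\le\frac12$. We claim that the proposition holds for $s$ as soon as there is a cut-off sequence $(\chi_i)$ for an exponent $s+a$ with $0\le a\le a_0$. Starting from Proposition~\ref{cutoff}, finitely many applications of this claim then cover $[s_0,6/5]$.

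For $\tau>0$, let $\varphi=\eta\chi_i\min\{1,G/\tau\}^{a/4}$. We have
$$G^s|\nabla\varphi|^4\le27\left(G^s|\nabla\eta|^4+\tau^{-a}G^{s+a}|\nabla\chi_i|^4+(a/4)^4N^2G^s\varphi^4\right).$$
Since $N^2\le\cE$, the last term is absorbed by the left side of \eqref{cacc}. We let $i\to\infty$ and then $\tau\to0$. Fatou's lemma yields
$$\int_M\cE\,G^s\eta^4\le54\,C_0\int_MG^s|\nabla\eta|^4<\infty .$$

Next let $f_\tau=\min\{1,(2G/\tau-1)_+\}$ with $\tau<1$. This function equals $1$ on $\{G\ge\tau\}$, vanishes on $\{G\le\tau/2\}$, and satisfies $|\nabla f_\tau|\le2|w|$. Hence
$$\int_M|\nabla(\chi_if_\tau)|^4G^s\le8\,(2/\tau)^a\int_M|\nabla\chi_i|^4G^{s+a}+128\int_{\{G<\tau\}}N^2G^s .$$
By what we have just proved, the last integral tends to $0$ with $\tau$. A diagonal sequence is therefore a cut-off sequence for the exponent $s$.
\end{proof}

\subsection{At the Euclidean exponent}
The following lower bound is an equality for a hyperplane.

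\begin{prop}\label{lower}
We have
$$\liminf_{\ve\to0^+}\ \ve\int_{\{G<1\}}N^2G^{\frac12+\ve}\ \ge\ 64\pi^3 .$$
\end{prop}

\begin{proof}
Let $0<\ve\le\frac14$ and $s=\frac12+\ve$. Let $(\chi_i)$ be a cut-off sequence for the exponent $s$. In this proof the constants $C$ do not depend on $\ve$. We estimate from both sides the quantity
$$K=\int_M\eta^4G^sr^{-4}\left(3-2|\nabla r|^2\right).$$

\emph{Upper bound.} This is a Hardy inequality, of the kind proved for minimal submanifolds in \cite{Car}. By \eqref{radial}, $\Div(r^{-3}\nabla r)=2r^{-4}(3-2|\nabla r|^2)$. As $M$ has dimension six, this holds in the sense of distributions across the isolated zeros of $r$. With $\varphi=\eta\chi_i$ we get
$$2\int_M\varphi^4G^sr^{-4}\left(3-2|\nabla r|^2\right)\le\int_M\varphi^3G^sr^{-3}\big(s\varphi|w|+4|\nabla\varphi|\big).$$
We use $3-2|\nabla r|^2\ge1$ and the inequalities of H\"older and Minkowski, and we let $i\to\infty$. This gives
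\begin{equation}\label{hardy}
2K^{1/4}\le s\left(\int_M\eta^4N^2G^s\right)^{1/4}+C .
\end{equation}
In particular $K$ is finite.

\emph{Lower bound.} The function $G$ is superharmonic, and so is $r^{-4}$ by \eqref{radial}. Hence $h=\min\{G,r^{-4}\}$ is superharmonic, and it is locally Lipschitz on $M\setminus\{o\}$. Both functions have the expansion \eqref{pole}, so
$$-\Delta h\ge4\pi^3\delta_o .$$
Moreover $h\le G^sr^{-4(1-s)}=G^sr^{-2+4\ve}$.

Let $\psi=(1+r^2)^{-2\ve}$ and $t=r^2/(1+r^2)\le1$. By \eqref{radial},
$$-\Delta\psi\le4\ve\,r^{-2-4\ve}\,t\left(6-2t|\nabla r|^2\right)\le4\ve\,r^{-2-4\ve}\left(6-2|\nabla r|^2\right)\le16\ve\,r^{-2-4\ve}\left(3-2|\nabla r|^2\right).$$
On $B$ we use instead that $|\Delta\psi|\le C\ve$ and that $h$ is integrable. Testing $-\Delta h$ against $\chi_i\psi$ for $i$ large, we obtain
\begin{align*}
4\pi^3&\le-\int_M\chi_ih\,\Delta\psi+\int_M\la\psi\nabla h-h\nabla\psi,\nabla\chi_i\ra\\
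&\le C\ve+16\ve K+C\int_MG^sr^{-2}\left(|w|+r^{-1}\right)|\nabla\chi_i| .
\end{align*}
Here we used $|\nabla h|\le h(|w|+4/r)$, $|\nabla\psi|\le\psi/r$ and $h\psi\le G^sr^{-2}$. The function $(N^2+r^{-4})G^s$ is integrable on $M\setminus B$, so the last integral tends to $0$ by H\"older's inequality. Hence $\liminf_{\ve\to0}\ve K\ge\pi^3/4$.

Together with \eqref{hardy}, this gives
$$\liminf_{\ve\to0^+}\ \ve\int_M\eta^4N^2G^s\ge4^4\cdot\frac{\pi^3}4=64\pi^3 .$$
The contribution of $\{G\ge1\}$ is at most $\ve\int_M\eta^4N^2G^{6/5}$, which tends to $0$.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

We first show that $A$ vanishes, then we identify the image, and finally we deduce the local statement.

\subsection{Flatness}
\begin{prop}\label{flat}
Under the hypotheses of Theorem~\ref{main}, we have $A=0$.
\end{prop}

\begin{proof}
Let $W$ be given by Corollary~\ref{coercive}~ii). For $\ve>0$ small, put $s=\frac12+\ve$ and $\omega=G^{1/2}\min\{1,G\}^\ve$. Almost everywhere,
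$$\Div(\omega W)=\omega\left(\Div_{1/2}W+\ve\,\mathbf 1_{\{G<1\}}\la W,w\ra\right).$$
Since $S\le\cD^{1/2}$, we have
$$\la W,w\ra\ge\tfrac12N^2-C(N+S)\cD^{1/2}\ge\left(\tfrac12-\sqrt\ve\right)N^2-\frac{C'}{\sqrt\ve}\,\cD .$$
So there is $c_1>0$ such that, for all small $\ve$,
\begin{equation}\label{divomega}
\Div(\omega W)\ge c_1\omega\cD+\ve\left(\tfrac12-\sqrt\ve\right)\mathbf 1_{\{G<1\}}N^2G^s\ge0 .
\end{equation}

Let $(\chi_i)$ be a cut-off sequence for the exponent $s$. We multiply \eqref{divomega} by $\chi_i$ and integrate by parts on $\{d>\delta\}$. We have $\omega\le G^s$ and $|W|\le C\cE^{3/4}$. By Proposition~\ref{moments} and H\"older's inequality, the term $\int\omega\la W,\nabla\chi_i\ra$ tends to $0$ as $i\to\infty$.

Near the pole, \eqref{pole} gives $w=-4d^{-1}\nabla d+o(d^{-1})$ and $Z=o(d^{-2})$, while $A$ and $z$ are smooth. Hence $\cD=o(d^{-4})$ and $W=-32d^{-3}\nabla d+o(d^{-3})$. As $\omega=d^{-2}(1+o(1))$, the boundary term satisfies
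$$\lim_{\delta\to0}\int_{\{d=\delta\}}\omega\la W,-\nabla d\ra=32\pi^3 .$$
By Fatou's lemma,
$$c_1\int_M\omega\cD+\left(\tfrac12-\sqrt\ve\right)\ve\int_{\{G<1\}}N^2G^{\frac12+\ve}\le32\pi^3 .$$
By Proposition~\ref{lower}, the lower limit of the second term as $\ve\to0$ is at least $32\pi^3$. Since $\omega$ increases to $G^{1/2}$, we conclude that $\int_MG^{1/2}\cD=0$. In particular $S=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
By Proposition~\ref{flat}, $F$ is a local isometry into $\Pi\setminus E$ for some hyperplane $\Pi$. Completeness away from $E$ implies that every path of finite length in $\Pi\setminus E$ lifts to $M$, starting from any preimage of its initial point. Since $\cH^4(E)=0$, almost every translate in $\Pi$ of a Lipschitz path or disc misses $E$. So $\Pi\setminus E$ is connected and simply connected. Thus $F$ is a covering of a simply connected space, hence an isometry.\qed

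\subsection{Proof of Theorem~\ref{local}}
In this subsection the origin is the puncture, and $r=|F|$. The case $E=\emptyset$ of Theorem~\ref{main} and the usual point-picking argument give a universal constant $C$ such that $|A|(x)\le C/\ell$ whenever the intrinsic ball of center $x$ and radius $\ell$ in a two-sided stable minimal hypersurface of $\R^7$ is relatively compact (this is also \cite[Corollary 1.3]{HLW}). In our situation,
$$|A|\le C/\min\{r,1-r\}.$$

Let $x_j\in M$ with $r(x_j)\to0$. By this bound, the immersions $F/r(x_j)$, pointed at $x_j$, subconverge smoothly to a two-sided stable minimal immersion into $\R^7\setminus\{0\}$ that is complete away from $0$. By Theorem~\ref{main}, the limit is the inclusion of $\Pi\setminus\{0\}$ for some hyperplane $\Pi$. It follows that $r|A|\to0$ uniformly as $r\to0$.

Choose $r_0<1/2$ such that $r|A|\le\frac1{10}$ on $\{r\le r_0\}$. On this set the function $f=r^2/2$ satisfies $\nabla^2f\ge\frac9{10}g$. Along the flow of $-\nabla f$ the norm $|\nabla f|$ decays exponentially, so each trajectory has finite length. Either it converges to a critical point, or $r$ tends to $0$ along it. Let $\Sigma$ be a connected component of $\{r<r_0\}$.

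Suppose first that $\Sigma$ contains a critical point. This point is a nondegenerate minimum. The ascending trajectories issued from it reach the level $r_0$ with bounded length, and their images stay away from the origin. They sweep out an open and closed subset of $\Sigma$, so $\Sigma$ is relatively compact in $M$.

Suppose now that $\Sigma$ contains no critical point. Along a trajectory we have $d|\nabla f|^2/df\ge\frac95$. Integrating from $r=0$ gives $|\nabla r|^2\ge\frac9{10}$ on $\Sigma$. The flow therefore identifies $\Sigma$ with the product of a connected level set and $(0,r_0)$. Each level set is complete, and its principal curvatures in $M$ are at least $\frac9{10r}$. By the Gauss equation its sectional curvature is at least $\frac4{5r^2}$, so it is compact by Myers' theorem.

For blow-ups at points of such a component, the bound on $|\nabla r|$ forces $0\in\Pi$. As the level sets are connected, the rescaled annuli of $\Sigma$ converge smoothly, with multiplicity one, to annuli of $\Pi$. Thus $F|_\Sigma$ defines an integral varifold of density one at the origin, and this varifold is stationary across the origin. By Allard's theorem \cite{All}, it is a smooth embedded disc of multiplicity one near $0$. So $F$ extends as a smooth immersion when one point is added to $\Sigma$.

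We add such a point to each component of the second kind. The resulting immersion is stable, because points have zero capacity. It is complete away from $\partial\bB$, because a curve along which $r\to0$ eventually stays in a single component $\Sigma$. The curvature estimate recalled above now gives $|A|\le C/(1-r)$.\qed

\appendix
\section{Two algebraic lemmas}

The inequalities of the first lemma are known; the second one is proved as in \cite[Lemma 3.1]{HLW}.

\begin{lemm}\label{eigen}
Let $A$ be a trace-free symmetric endomorphism of $\R^6$ and $S=|A|^2$. Then $|AX|^2\le\frac56S|X|^2$ for every vector $X$, and $|(A^2)^\circ|^2\le\frac8{15}S^2$.
\end{lemm}

\begin{proof}
Let $a_1,\dots,a_6$ be the eigenvalues of $A$. Their sum is zero, so $a_i^2\le5(S-a_i^2)$, which is the first inequality. Expanding and using $\sum a_i=0$ again, we find
$$0\le\sum_{i<j}\left(a_ia_j+\frac{a_i^2+a_j^2}4-\frac S{20}\right)^2=\frac{21}{40}S^2-\frac34\sum_ia_i^4 .$$
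Hence $|(A^2)^\circ|^2=\sum_ia_i^4-\frac16S^2\le\left(\frac7{10}-\frac16\right)S^2=\frac8{15}S^2$.
\end{proof}

The next lemma is a directional form of the refined Kato inequality of \cite{SSY}.

\begin{lemm}\label{kato}
On a minimal hypersurface of $\R^7$, every tangent vector $X$ satisfies
$$|\la\nabla S,X\ra|\le2|\nabla A|\left(\tfrac13S|X|^2+\tfrac12|AX|^2\right)^{1/2}\le\sqrt3\,|\nabla A|\,S^{1/2}|X| .$$
\end{lemm}

\begin{proof}
By the Codazzi equation and minimality, $\nabla A$ is totally symmetric and trace free. Therefore $\la\nabla S,X\ra=2\la\nabla A,T_0\ra$, where $T_0$ is the trace-free part of
$$T_{ijk}=\tfrac13\left(A_{ij}X_k+A_{jk}X_i+A_{ki}X_j\right).$$
We have $|T|^2=\frac13S|X|^2+\frac23|AX|^2$, and the trace of $T$ is the vector $p=\frac23AX$. In dimension six,
$$(T-T_0)_{ijk}=\tfrac18\left(g_{ij}p_k+g_{jk}p_i+g_{ki}p_j\right),$$
and the squared norm of this tensor is $\frac38|p|^2=\frac16|AX|^2$. So $|T_0|^2=\frac13S|X|^2+\frac12|AX|^2$, which gives the first inequality. The second one follows from Lemma~\ref{eigen}.
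\end{proof}

\begin{thebibliography}{CCMMR26}

\bibitem[All72]{All} W. K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem[Bel25]{Bel} C. Bellettini. Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi. \emph{Invent. Math.} 240 (2025).

\bibitem[CCMMR26]{CCMMR} X. Cabr\'e, G. Catino, L. Mari, P. Mastrolia and A. Roncoroni. Gradient estimates for the Green kernel under spectral Ricci bounds, and the stable Bernstein theorem in $\R^4$. arXiv:2604.14393.

\bibitem[Car97]{Car} G. Carron. In\'egalit\'es de Hardy sur les vari\'et\'es riemanniennes non-compactes. \emph{J. Math. Pures Appl.} 76 (1997), 883--891.

\bibitem[CMR24]{CMR} G. Catino, P. Mastrolia and A. Roncoroni. Two rigidity results for stable minimal hypersurfaces. \emph{Geom. Funct. Anal.} 34 (2024), 1--18.

\bibitem[Cho25]{Cho} O. Chodosh. Minimal surfaces and comparison geometry. ICM 2026, arXiv:2510.04481.

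\bibitem[CL24]{CL} O. Chodosh and C. Li. Stable minimal hypersurfaces in $\R^4$. \emph{Acta Math.} 233 (2024), 1--31.

\bibitem[CLMS24]{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker. Stable minimal hypersurfaces in $\R^5$. arXiv:2401.01492.

\bibitem[Col12]{Col} T. H. Colding. New monotonicity formulas for Ricci curvature and applications. I. \emph{Acta Math.} 209 (2012), 229--263.

\bibitem[dCP79]{dCP} M. do Carmo and C. K. Peng. Stable complete minimal surfaces in $\R^3$ are planes. \emph{Bull. Amer. Math. Soc. (N.S.)} 1 (1979), 903--906.

\bibitem[FCS80]{FS} D. Fischer-Colbrie and R. Schoen. The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature. \emph{Comm. Pure Appl. Math.} 33 (1980), 199--211.

\bibitem[GL86]{GL} R. Gulliver and H. B. Lawson, Jr. The structure of stable minimal hypersurfaces near a singularity. \emph{Proc. Sympos. Pure Math.} 44 (1986), 213--237.

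\bibitem[HLW26]{HLW} H. Hong, H. Li and G. Wang. The stable Bernstein theorem in $\R^7$. arXiv:2609.15720.

\bibitem[HW26]{HW} H. Hong and G. Wang. The singular stable Bernstein problem in $\R^{n+1}$ for $3\le n\le5$. arXiv:2612.26779.

\bibitem[Maz24]{Maz} L. Mazet. Stable minimal hypersurfaces in $\R^6$. arXiv:2405.14676.

\bibitem[MS73]{MS} J. H. Michael and L. M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26 (1973), 361--379.

\bibitem[MX26]{MX} P. Minter and Z. Xiao. An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set. arXiv:2605.05041.

\bibitem[Pog81]{Pog} A. V. Pogorelov. On the stability of minimal surfaces. \emph{Dokl. Akad. Nauk SSSR} 260 (1981), 293--295.

\bibitem[SS81]{SS} R. Schoen and L. Simon. Regularity of stable minimal hypersurfaces. \emph{Comm. Pure Appl. Math.} 34 (1981), 741--797.

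\bibitem[SSY75]{SSY} R. Schoen, L. Simon and S.-T. Yau. Curvature estimates for minimal hypersurfaces. \emph{Acta Math.} 134 (1975), 275--288.

\bibitem[Sim68]{Sim} J. Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math.} 88 (1968), 62--105.

\end{thebibliography}

\end{document}
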